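\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\def\A{{\cal A}}\def\B{{\cal B}}\def\C{{\cal C}}\def\D{{\cal D}}
\def\H{{\cal H}}\def\K{{\cal K}}\def\M{{\cal M}}\def\N{{\cal N}}\def\P{{\cal P}}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}
\def\Ad{{\mathrm{Ad}}}\def\Hom{{\mathrm{Hom}}}\def\Tr{{\mathrm{Tr}}}
\def\ch{{\mathrm{ch}}}\def\res{{\mathrm{res}}}
\def\l{\lambda}\def\e{{\mathbf e}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\title{\huge Permutation Orbifolds and Modularity of Conformal Nets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the fixed point net of $\A^{\otimes n}$ under an arbitrary group
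of permutations. For every conformal net $\A$, rational or not, we classify
the irreducible representations of this orbifold. When $\A$ is completely
rational we compute the $S$ matrix and the fusion rules of the orbifold, for
all $n$ and all groups, and we show that the braiding determines the central
charge modulo $8$. As an application we prove the modularity conjecture for
conformal nets: the characters of every completely rational net converge, and
they transform under $SL(2,\Z)$ by the matrices $S,T$ of the braiding.
\end{abstract}

\newpage

\section{Introduction}
Let $\A$ be a conformal net, let $G$ be a group of permutations of $n$
letters, and let $\B=(\A^{\otimes n})^G$ be the permutation orbifold. Kac,
Longo and Xu \cite{KLX} used the solitons of \cite{LX} to list the irreducible
representations of $\B$ when $\A$ is completely rational and $G$ is the cyclic
or the full symmetric group. They found the fusion rules for $n=2$, and asked
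about $n>2$. In this paper we remove rationality from the first result and the
restriction on $n$ from the second, with $G$ arbitrary in both.\par
Completeness of the list in \cite{KLX} is proved by adding up indices, which
needs rationality. We invert the construction of the solitons instead
(Th.~\ref{allsolitons}), and obtain in Th.~\ref{allreps} all irreducible
representations of $\B$ for any $\A$. Neither strong additivity nor finite
index is assumed. Th.~\ref{allsolitons} is the analogue for nets of a theorem
of Barron, Dong and Mason on vertex operator algebras \cite{BDM}. The passage
from twisted solitons to representations of an orbifold is due to M\"uger
\cite{Mu} in the rational case and to Mar\'{\i}n-Salvador \cite{MS} in
general.\par
For completely rational $\A$ we determine the action of $SL(2,\Z)$ on the
sectors of $\B$ in Th.~\ref{main}, and the $S$ matrix and the fusion rules in
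Th.~\ref{fusion}. The answer is the one which Bantay derived on physical
grounds \cite{B1}, extending \cite{BHS}. Xu \cite{X2} obtained part of it for
cyclic orbifolds of nets, and the case $n=2$ has been treated for modular
categories in \cite{EJP,LiR}. Fusion of twisted sectors before taking fixed
points is studied in \cite{BJ,Gui}. Our proof uses Xu's method of comparing a
net with its subnets, and iterated orbifolds and the Galois action as in
\cite{B1,B2}. It also requires two signs which are not determined in
\cite{KLX}, and we find both from the positivity of the natural cone.
Th.~\ref{central} improves the congruence $c\equiv c_0 \bmod 4$ of
\cite[Lemma 9.7]{KLX} to a congruence modulo $8$, and Prop.~\ref{tau} proves
the conjecture stated after \cite[Lemma 9.3]{KLX}.\par
For vertex operator algebras the $S$ matrix of a cyclic orbifold is deduced from
the modular invariance of trace functions (cf.\ \cite{DRX}), which goes back to
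Zhu \cite{Z}. For nets, modular invariance of the characters is a conjecture
(cf.\ \cite{GF}, \cite{KL}, \cite[Conj.~9.1]{K}). To our knowledge it has been
available only through vertex operator algebras (cf.\ \cite{Z,Hu,O}) or in
examples. We argue in the opposite direction, and deduce from Th.~\ref{main}
that the conjecture holds for every completely rational net
(Th.~\ref{modular}). The reason is that the $S$-transform of a character is
positive on the imaginary axis (Prop.~\ref{positive}), and this positivity,
imposed on all permutation orbifolds at once, forces modular invariance.
Convergence of the vacuum character was recently proved for all conformal nets
by Henriques and Tener \cite{HT} (cf.\ also \cite{X3}), and a relation between
modular invariance and the two-interval algebra is discussed from the physical
side in \cite{BCKLM}. It follows that the statistical dimension always equals
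the asymptotic dimension of Kac and Wakimoto (Cor.~\ref{KW}), another
conjecture recalled in \cite{KLX}.\par
The plan is as follows. \S2 states the known results that we use. \S3 treats
general orbifolds; its result is known, and we include a proof in our
conventions. In \S4 we classify solitons and representations for an arbitrary
net. From \S5 on the net is completely rational. The two signs are found in
\S5, the fusion rules in \S6, and modularity is proved in \S7.

\section{Conformal nets on $S^1$}
\subsection{Representations and solitons}\label{reps}
We put $S^1=\R/2\pi\Z$ and $\e(z)=e^{2\pi iz}$. An {\it interval} is a
non-empty open interval $I\subset\R$ of length $|I|<2\pi$; the algebra $\A(I)$
depends only on the image of $I$ in $S^1$. Conformal nets are as in
\cite[\S3]{KLX}: local, irreducible and diffeomorphism covariant. We exclude
the net $\A(I)=\mathbb C$. We write $\H,\Omega,\omega,U,c$ for the vacuum
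space, vector and state, the projective representation of
${\rm Diff}(S^1)$ and the central charge. Hilbert spaces are separable and
inner products are linear in the first variable.

Each $\A(I)$ is a type III factor, generated by the algebras of any family of
subintervals covering $I$ (additivity). Haag duality holds, so $U(f)\in\A(I)$
if $f$ is supported in $I$. The split property is automatic \cite{MTW}.

By a {\it soliton} we mean a family of normal unital representations $\pi_I$ of
the $\A(I)$ on one Hilbert space, compatible with inclusions of intervals of
$\R$. It is a {\it representation} if $\pi_{I+2\pi}=\pi_I$. A representation
$\l$ is covariant under a positive energy representation $U_\l$ of the
universal cover of the M\"obius group, with values in the von Neumann algebra
generated by $\l$. Rotation by $y$ is implemented by $e^{iyL_0}$.

Let $\l$ be irreducible. Then $\e(L_0)$ is the scalar
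$\omega_\l=\e(\Delta_\l)$, where $\Delta_\l$ is the lowest eigenvalue of $L_0$.
The Virasoro algebra acts on $\H_\l$ with central charge $c$, and the stress
tensors satisfy $\l_I(e^{i{\sf T}(f)})=e^{i{\sf T}_\l(f)}$ for real vector
fields $f$ supported in $I$. We normalize them by
${\sf T}(\partial_\theta)=L_0-c/24$.

{\sc Refs:} \cite{GF,DFK,Ca,W}.

\subsection{Genus 0 $S,T$-matrices}
Let $\A$ be completely rational. Its sectors form a modular category with
twists $\omega_\l$, dimensions $d_\l$ and $\mu_\A=\sum_\l d_\l^2$ \cite{KLM}.
Tensor products of such nets are completely rational, and their irreducible
representations are the tensor products of irreducible ones \cite{KLM}. The
orbifold by a faithful action of a finite group $G$ is completely rational with
$\mu$-index $|G|^2\mu_\A$ \cite{X1}. Define $Y,S,T$ and $c_0\in\R/8\Z$ by
\begin{gather*}
Y_{\l\nu}=\sum_\rho N_{\l\nu}^\rho\frac{\omega_\l\omega_\nu}{\omega_\rho}d_\rho,
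\qquad S=\mu_\A^{-1/2}Y,\qquad
T^a={\rm Diag}\,\e\big(a(\Delta_\l-\tfrac c{24})\big)\quad(a\in\Q),\\
p_-:=\sum_\l d_\l^2\omega_\l^{-1}=\mu_\A^{1/2}\,\e(-c_0/8).
\end{gather*}
Note that our $T$ contains $c$, not $c_0$. The matrix $S$ is unitary and
symmetric, $S^2$ is the conjugation matrix, the Verlinde formula holds, and
\begin{equation}\label{gauss}
(ST)^3=\e\big(\tfrac{c_0-c}8\big)S^2,\qquad
\sum_\l d_\l\omega_\l^{-1}\overline{Y_{\l\nu}}=p_-\omega_\nu d_\nu .
\end{equation}
Let $R(\A)$ be the complex vector space whose basis is the set of irreducible
sectors. Matrices act on it from the right: $\l S=\sum_\nu S_{\l\nu}\nu$. If
$c\equiv c_0\bmod 8$, there is a representation $\varrho$ of $SL(2,\Z)$ taking
$\mat0{-1}10$, $\mat1101$ to $S,T$. We then denote these two group elements
also by $S,T$, and write $v\gamma$ for $v\varrho(\gamma)$.

\begin{lemma}\label{known}
(1) {\rm(\cite[Th.~6.5]{BE}, \cite{KO})} If $\B\subset\A$ is a subnet of
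finite index, the restriction map $\res:R(\A)\to R(\B)$ commutes with $S$.\par
(2) {\rm(\cite{B3}, \cite[Th.~7.5]{NS})} Let $\rho$ be irreducible and let
$R\in\Hom(1,\rho^2)$ be an isometry. The Frobenius--Schur indicator
$d_\rho R^*\rho(R)\in\{\pm1\}$ is equal to
$\mu_\A^{-1}\sum_{i,j}N_{ij}^\rho d_id_j(\omega_i/\omega_j)^2$.\par
(3) {\rm(\cite[Th.~II]{DLN})} Assume $c\equiv c_0\bmod8$. Then $T$ has finite
order. If $N$ is a multiple of this order, $\varrho$ factors through
$SL(2,\Z/N)$ and has entries in $\Q(\e(1/N))$. If $ab\equiv1\bmod N$, the
automorphism $\e(1/N)\mapsto\e(a/N)$ takes the matrix $S$ to $T^aST^bST^a$.
\end{lemma}

\subsection{The natural cone and the two-interval inclusion}\label{cone}
Let $\A$ be completely rational. For $0<\delta<\pi/2$ put
\[
I_+=(0,\pi),\quad I_0=(\delta,\pi-\delta),\quad
I_1=(\delta-\pi,\pi-\delta),\quad I_2=I_1+\pi .
\]
Let $J$ and $\P$ be the modular conjugation and the natural cone of
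$\M=\A(I_+)$ and $\Omega$. The cone is self-dual, it is also the cone of $\M'$,
and $xJxJ\P\subset\P$ for $x\in\M$. Every automorphism of $\M$ is implemented
by a unitary which maps $\P$ onto $\P$ and commutes with $J$.

The operator $J$ implements the reflection $j:\theta\mapsto-\theta$, and
$JU(f)J=U(jfj)$ up to a phase, by the uniqueness of $U$ \cite{CW}. It follows
that
\begin{equation}\label{odd}
U(f)\P=\P\quad\text{for a suitable phase of $U(f)$, if }fj=jf .
\end{equation}
Indeed $e^{i\pi L_0}$ preserves $\P$, so we may assume $fI_+=I_+$. If $w$ is
the unitary just described for $\Ad\, U(f)|_\M$, then $w^*U(f)$ commutes with
$\M$ and with $J\M J$, so it is a scalar.

Let $\l$ be irreducible and localized in $I_0$, with left inverse $\Psi_\l$.
Let $\xi\in\P$ represent the state $\omega\Psi_\l$ of $\M$. The {\it standard
implementation} of $\l$ \cite[App.~A]{GL} is the isometry
$V_\l:x\Omega\mapsto\l(x)\xi$, $x\in\M$. It satisfies
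\begin{equation}\label{V}
V_\l x=\l(x)V_\l\quad(x\in\M),\qquad V_\l J=JV_\l,\qquad V_\l\P\subset\P .
\end{equation}
The second relation is Takesaki's theorem for the expectation $\l\Psi_\l$, and
the third follows from $V_\l xJxJ\Omega=\l(x)J\l(x)J\xi$. Thus
$V_\l\in\Hom(1,\l\bar\l)$, where $\bar\l=\Ad J\cdot\l\cdot\Ad J$ is a conjugate
localized in $-I_0$. By strong additivity and duality $V_\l$ belongs to
$\hat\N:=\A(I_1)\cap\A(I_2)$.

Let $\N=\A(I_0)\vee\A(-I_0)$. By \cite{KLM}, $\N\subset\hat\N$ is an
irreducible inclusion of index $\mu_\A$ with dual canonical endomorphism
$\bigoplus_\l\l\bar\l|_\N$, whose summands are irreducible and inequivalent.
With $E:\hat\N\to\N$ the expectation, one has
\begin{equation}\label{LR}
\hat\N=\bigoplus_\l V_\l^*\N,\qquad (V_\l^*\N)^*=V_{\bar\l}^*\N,\qquad
E(V_\l V_\nu^*)=\delta_{\l\nu}d_\l^{-2},
\end{equation}
where each sector is represented by an endomorphism localized in $I_0$.

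For $I=I_0,I_+$ let $D_I$ be $d_\l$ times the relative modular operator of
$\omega\Psi_\l$ and $\omega$ on $\A(I)$. So $\A(I)\Omega$ is a core for
$D_I^{1/2}$ and $\|D_I^{1/2}x\Omega\|^2=d_\l\,\omega\Psi_\l(xx^*)$. Longo's
theorem \cite{L} states that $D_I^{it}=U_\l(\Lambda_I(-2\pi t))$, with
$\Lambda_I$ the dilations of $I$. Hence \cite[Prop.~3.1]{BDL} gives
\begin{equation}\label{BDL}
D_{I_+}^{1/4}D_{I_0}^{-1/4}\subset e^{-\ell L_0}W_\l .
\end{equation}
Here $L_0$ is taken in the representation $\l$, $W_\l$ is unitary, and the
inner distance $\ell=\ell(\delta)$ depends only on $\delta$ and takes all
positive values.

We also need the following form of the monodromy. Put
$y(\sigma,\rho)=Y_{\sigma\rho}/d_\sigma d_\rho$. The opposite convention for
the braiding replaces $y$ by $\bar y$ throughout, which affects none of our
uses of the lemma.
\begin{lemma}\label{loop}
Let $\sigma,\sigma'$ be irreducible and localized in $I_0,-I_0$, let
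$v\in\Hom(1,\sigma\sigma')$ be an isometry, and let $\rho$ be an irreducible
representation. Then:\par
(1) $\rho_{I_2}(v)^*\rho_{I_1}(v)=\overline{y(\sigma,\rho)}$;\par
(2) if $\rho$ is localized in $(-\delta,\delta)$, its left inverse on $\A(I_1)$
satisfies $\Psi_\rho(v)=y(\sigma,\rho)v$.
\end{lemma}
\begin{proof}
We may localize $\rho$ as in (2), so that $\rho_{I_2}={\rm id}$. In $I_1$ use
the braiding which is trivial when its first argument lies to the left of the
second. By naturality
$\rho(v)=\epsilon(\sigma,\rho)\sigma(\epsilon(\sigma',\rho))v=mv$, where
$m=\epsilon(\sigma,\rho)$. Since $\epsilon(\rho,\sigma)=1$, $m$ is the
monodromy, and $\Psi_\rho(m^*)=\Psi_\sigma(m^*)=y(\sigma,\rho)$ (cf.\
\cite[\S3.3]{KLX}). Therefore $v^*\rho(v)=v^*\sigma'(m)v=\Psi_\sigma(m)$ and
$\Psi_\rho(v)=\Psi_\rho(m^*\rho(v))=\Psi_\rho(m^*)v$.
\end{proof}

{\sc Refs:} \cite{T,GL,ILP,KLM}.

\section{Twisted solitons in general orbifolds}
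Let a finite group $G$ act faithfully on an arbitrary conformal net $\D$ by
vacuum preserving automorphisms $\beta_g$, and let $\B=\D^G$. A soliton $\pi$
of $\D$ is {\it $g$-twisted} if $\pi_{I+2\pi}=\pi_I\beta_g$ for all $I$. It
then restricts to a representation of $\B$. If $\pi$ is irreducible, let
$G_\pi=\{h:\pi\beta_h\simeq\pi\}$. Unitaries $u_h$ with
$\Ad\, u_h\cdot\pi=\pi\beta_h$ form a projective representation of $G_\pi$. Write
$\H_\pi=\bigoplus_\sigma \K_{\pi,\sigma}\otimes \H_\sigma$, where $\sigma$ runs
through all irreducible projective representations of $G_\pi$ with the cocycle
of $u$.
\begin{proposition}[cf.\ \cite{KLX,Mu,MS}]\label{general}
The multiplicity spaces $\K_{\pi,\sigma}$ are non-zero irreducible
representations of $\B$, and every irreducible representation of $\B$ is of
this form. Two of them are equivalent if and only if the pairs $(\pi,\sigma)$
are conjugate under $G$.
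\end{proposition}
\begin{proof}
The centralizer of $\omega$ in $\D(I)$ is trivial, so the action on $\D(I)$ is
outer. Hence a rescaled Pimsner--Popa basis gives finitely many $m_i\in\D(I)$
with $\sum_im_i\beta_g(m_i^*)=\delta_{g,1}$. If $E_G$ is the average over $G$,
this implies
\begin{equation}\label{PP}
x=|G|\sum_i m_iE_G(m_i^*x),\qquad x\in\D(\tilde I),\ \tilde I\supset I .
\end{equation}
A {\it covariant pair} is a soliton $\pi$ of $\D$ with a unitary representation
of $G$ implementing $\beta$. Its $G$-invariant vectors carry a soliton of $\B$.
Conversely, given a soliton $\rho$ of $\B$ on $\K$, complete
$\D(I)\otimes_{\B(I)}\K$ for the inner product
$(x\otimes\xi,y\otimes\eta)=(\rho(E_G(y^*x))\xi,\eta)$. By (\ref{PP}),
inclusions of intervals induce unitaries between these spaces. Since $\R$ is
simply connected we can identify them all, and we get a covariant pair with
invariant subspace $\K$. Every covariant pair arises in this way, because the
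projection $q$ onto its invariant vectors satisfies
$|G|\sum_i\pi(m_i)q\pi(m_i^*)=1$. So the two categories are equivalent.

Suppose that $\rho$ is a representation, and choose an interval $K$ strictly
between $I$ and $I+2\pi$. For $b\in\B(I)$ the operators $\pi_I(b)$ and
$\pi_{I+2\pi}(b)$ commute with $\pi_K(\D(K))$ and agree on $\K$, so they are
equal. Thus $x\otimes y\mapsto\pi_I(x)\pi_{I+2\pi}(y)$ is well defined on the
algebraic tensor product $\D(I)\otimes_{\B(I)}\D(I)$. Let $Q_g$ be the image of
$z_g=\sum_i\beta_g(m_i)\otimes m_i^*$. By (\ref{PP}), the map
$x\otimes y\mapsto(x\beta_g(y))_{g}$ is a bijection onto $\bigoplus_g\D(I)$
with inverse $(a_g)\mapsto\sum a_gz_g$. It follows that $Q_g$ depends neither
on the $m_i$ nor on $I$, and that
\[
\sum_gQ_g=1,\qquad Q_g\pi_{I+2\pi}(y)=\pi_I(\beta_g(y))Q_g .
\]
Every interval $K$ lies strictly between some $I$ and $I+2\pi$, so by locality
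$Q_g$ is in the center of the von Neumann algebra generated by $\pi$. Then
$Q_hQ_g=\pi_I(\sum_i\beta_h(m_i)\beta_g(m_i^*))Q_g=\delta_{g,h}Q_g$. Hence the
$Q_g$ are central projections, and $\pi$ is $g$-twisted on the range of $Q_g$.

So representations of $\B$ correspond to covariant pairs in which $\pi$ is a
sum of twisted solitons. If the pair is irreducible, $G$ acts ergodically on
the commutant of $\pi$, which is therefore finite dimensional. By Clifford
theory the irreducible pairs are those induced from the $G_\pi$-covariant pairs
$\H_\pi\otimes\overline{\H_\sigma}$ with $\pi$ irreducible, and $(\pi,\sigma)$
is unique up to conjugacy. The invariant subspace of this pair is
$\K_{\pi,\sigma}$.
\end{proof}

\section{Identifying all the solitons of permutation orbifolds}
In this section $\A$ is any conformal net, $\D=\A^{\otimes n}$,
$G\subset\mathbb P_n$ is any group of permutations, and $\B=\D^G$. We write
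$x^{(i)}$ for $x$ placed in the $i$-th factor, so that
$\beta_g(x^{(i)})=x^{(gi)}$.

\subsection{Construction of solitons}
For $r\geq1$ let $\Phi_{r,I}:\A(I)\to\A(I/r)$ be $\Ad\, U(f)$, where $f$ is any
diffeomorphism with $f(\theta)=\theta/r$ on $I$. Let $C(g)$ be the set of
cycles of $g$, including fixed points. For $\kappa\in C(g)$ let $r_\kappa$ be
its length, and fix a letter $i_\kappa$ in it. Following \cite{LX,KLX}, for a
representation $\psi$ of $\A^{\otimes C(g)}$ we put
\begin{equation}\label{soliton}
\pi_{g,\psi,I}\big(x^{(g^mi_\kappa)}\big)
=\psi\big(\Phi_{r_\kappa,I+2\pi m}(x)^{(\kappa)}\big),
\qquad x\in\A(I),\ m\in\Z .
\end{equation}
This defines a normal representation of $\D(I)$. In fact, for each $\kappa$ the
$r_\kappa$ arcs $(I+2\pi m)/r_\kappa$ have disjoint closures, so the split
property gives a normal homomorphism from $\A(I)^{\otimes r_\kappa}$ into some
$\A(K_\kappa)$. A rotation of a single factor is implemented in $\psi$ by a
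unitary commuting with the other factors (cf.\ \S\ref{reps}). Such rotations
move all the $K_\kappa$ into one interval, so $\psi$ is normal on
$\bigotimes_\kappa\A(K_\kappa)$. By (\ref{soliton}), $\pi_{g,\psi}$ is a
$g$-twisted soliton.

\subsection{The inverse construction}
The next lemma uses the method by which covariance of representations is proved
in \cite{DFK,H}.
\begin{lemma}\label{extend}
Let $\C$ be a conformal net and $0<\varepsilon\leq\pi$. Let $\psi_K$ be a
compatible family of normal representations of $\C(K)$, given for the arcs
$K\subset S^1$ with $|K|<\varepsilon$, whose ranges commute for disjoint arcs.
Then the family extends uniquely to a representation of $\C$.
\end{lemma}
\begin{proof}
Call an arc $L$ good if $\C(L)$ has a normal representation $\psi_L$ which
agrees with $\psi_K$ whenever $K\subset L$ and $|K|<\varepsilon/2$. By
additivity $\psi_L$ is unique, and the $\psi_L$ are compatible with each other
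and with the given family. Short arcs are good. Diffeomorphisms supported in
arcs of length less than $\varepsilon/2$ generate a group which is transitive
on arcs. So it is enough to show that $fL$ is good if $L$ is good and $f$ is
supported in an arc $K_0$ with $|K_0|<\varepsilon/2$.

Put $u=\psi_{K_0}(U(f))$ and $\psi_{fL}=\Ad\, u\cdot\psi_L\cdot\Ad\, U(f)^*$. Let
$K\subset fL$ with $|K|<\varepsilon/2$. If $K$ meets $K_0$, then $K\cup K_0$ is
an arc of length less than $\varepsilon$ containing $f^{-1}K$, and
$\psi_{fL}=\psi_K$ on $\C(K)$ because $\psi_{K\cup K_0}$ is a homomorphism.
Otherwise $U(f)$ commutes with $\C(K)$ and $u$ commutes with $\psi_K(\C(K))$,
and the same equality holds.
\end{proof}

\begin{theorem}\label{allsolitons}
The map $\psi\mapsto\pi_{g,\psi}$ is a bijection from the representations of
$\A^{\otimes C(g)}$ on a Hilbert space onto the $g$-twisted solitons of $\D$ on
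that space. It preserves the spaces of intertwiners.
\end{theorem}
\begin{proof}
Let $\pi$ be $g$-twisted. For $|K|<\pi/n$ and $x\in\A(K)$ put
\[
\psi_K(x^{(\kappa)})=
\pi_{r_\kappa K}\big(\Phi_{r_\kappa,r_\kappa K}^{-1}(x)^{(i_\kappa)}\big).
\]
This is unchanged under $K\mapsto K+2\pi$, since $g^{r_\kappa}$ fixes
$i_\kappa$. Take two such intervals $K,\tilde K$. The intervals $r_\kappa K$
and $r_\kappa\tilde K$, $\kappa\in C(g)$, have total length less than $2\pi$.
So one interval $I$ contains translates $r_\kappa K-2\pi m_\kappa$ and
$r_\kappa\tilde K-2\pi\tilde m_\kappa$ of all of them. As $\pi$ is $g$-twisted,
$\psi_K$ is $\pi_I$ composed with embeddings of the copies of $\A(K)$ into the
distinct factors $g^{m_\kappa}i_\kappa$ of $\D(I)$. Hence $\psi_K$ is a normal
representation of $\A(K)^{\otimes C(g)}$.

Suppose that $K,\tilde K$ are disjoint in $S^1$. Embeddings belonging to $K$
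and to $\tilde K$ go into the same factor only if they have the same $\kappa$
and $m_\kappa\equiv\tilde m_\kappa\bmod r_\kappa$, and in that case the two
translates are disjoint. So the ranges of $\psi_K$ and $\psi_{\tilde K}$
commute, and Lemma \ref{extend} gives a representation $\psi$. On short
intervals this construction and (\ref{soliton}) are inverse to each other and
have the same intertwiners. The theorem follows by additivity.
\end{proof}

\subsection{The irreducible representations}
A permutation $k$ maps $C(g)$ onto $C(kgk^{-1})$, and so takes $\psi$ to a
representation $k\psi$ of $\A^{\otimes C(kgk^{-1})}$. Put
$G_{g,\psi}=\{h\in G: hg=gh,\ h\psi\simeq\psi\}$.
\begin{theorem}\label{allreps}
Let $\A$ be any conformal net and $G\subset\mathbb P_n$ any subgroup. The
irreducible sectors of $(\A^{\otimes n})^G$ are in bijection with the
$G$-orbits of triples $(g,\psi,\sigma)$, where $g\in G$, $\psi$ is an
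irreducible sector of $\A^{\otimes C(g)}$, and $\sigma$ is an irreducible
projective representation of $G_{g,\psi}$ with the cocycle of its action on
$\H_\psi$. The sector $(g,\psi,\sigma)$ is the multiplicity space of $\sigma$
in $\pi_{g,\psi}$. If $\psi$ is a tensor product of representations of $\A$,
the cocycle is trivial.
\end{theorem}
\begin{proof}
By (\ref{soliton}), $\pi_{g,\psi}\beta_k^{-1}$ differs from
$\pi_{kgk^{-1},k\psi}$ by rotations of the single factors, so these solitons
are equivalent. By Th.~\ref{allsolitons} the irreducible $g$-twisted solitons
are the $\pi_{g,\psi}$ with $\psi$ irreducible, and the stabilizer of
$\pi_{g,\psi}$ is $G_{g,\psi}$. Now apply Prop.~\ref{general}.

Let $\psi=\bigotimes_\kappa\psi(\kappa)$, with one fixed representative for
each sector of $\A$, and let $h\in G_{g,\psi}$. Write
$hi_\kappa=g^{m_\kappa}i_{h\kappa}$. Let $u_h$ act on the factor $\kappa$ by
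$\e(m_\kappa(L_0-\Delta_{\psi(\kappa)})/r_\kappa)$ and then move it to the place
$h\kappa$. By (\ref{soliton}) $u_h$ implements $\beta_h$. Since
$L_0-\Delta_{\psi(\kappa)}$ has integer spectrum, $h\mapsto u_h$ is a true
representation.
\end{proof}
For product representations we always use this $u$, as in \cite[\S8]{KLX}. Up
to unitary equivalence the pair $(\pi_{g,\psi},u)$ does not depend on the
letters $i_\kappa$. The following formula is in \cite[\S6]{LX} for one cycle.
\begin{lemma}\label{L0}
Let $\psi=\bigotimes_\kappa\psi(\kappa)$ be irreducible. In the representation
$\pi_{g,\psi}$ of $\B$,
\[
L_0-\frac{nc}{24}=\sum_\kappa\frac1{r_\kappa}\Big(L_0^{(\kappa)}-\frac c{24}\Big),
\qquad
\e\Big(L_0-\frac{nc}{24}\Big)=u_g\prod_\kappa
\e\Big(\frac{\Delta_{\psi(\kappa)}-c/24}{r_\kappa}\Big).
\]
\end{lemma}
\begin{proof}
In our normalization the anomalous term in the transformation law of ${\sf T}$
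is the Schwarzian derivative in the variable $\theta$, which vanishes for
$\theta\mapsto\theta/r$. So for a vector field $f$ supported in an interval,
the stress tensor of $\B$ in $\pi_{g,\psi}$ is
$\sum_\kappa{\sf T}_{\psi(\kappa)}(f_\kappa)$, where $f_\kappa$ is the lift of
$f$ to the $r_\kappa$-fold cover. Sum over a partition of unity, and note that
$\partial_\theta$ lifts to $\partial_\theta/r_\kappa$. The resulting symmetric
operator agrees with each side of the first formula on a core of that side, so
the two sides are equal. The second formula follows from the definition of
$u_g$.
\end{proof}

\section{Two signs in cyclic orbifolds}
From now on $\A$ is completely rational. An irreducible $\psi$ is then a
labeling of the cycles of $g$ by sectors of $\A$. We denote a constant labeling
by its value, and identify $\sigma$ with its character.
\begin{lemma}\label{current}
Let $G$ be abelian, and identify $\chi\in\hat G$ with the sector $(1,1,\chi)$
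of $\B$. Then:\par
(1) $\chi\cdot(g,\psi,\sigma)=(g,\psi,\chi\sigma)$;\par
(2) $S_{\chi\rho,\rho'}=\overline{\chi(g')}S_{\rho\rho'}$ if
$\rho'=(g',\psi',\sigma')$;\par
(3) the first entries of the triples multiply under fusion.
\end{lemma}
\begin{proof}
Ad (1): Choose a unitary $w\in\D(I)$ with $\beta_h(w)=\chi(h)w$ \cite{ILP}.
Then $\pi_{g,\psi}(w)$ maps the $\sigma$-eigenspace of $u$ onto the
$\chi\sigma$-eigenspace. So $(g,\psi,\chi\sigma)$ is $(g,\psi,\sigma)$ composed
with $\Ad\, w^*$, and in particular $\chi=[\Ad\, w^*]$.\par
Ad (2): By the Verlinde formula the factor is
$S_{\chi\rho'}/S_{1\rho'}=\omega_\chi\omega_{\rho'}/\omega_{\chi\rho'}$, which
is $\overline{\chi(g')}$ by Lemma \ref{L0}.\par
Ad (3): Multiply the summation index in the Verlinde formula by $\chi$ and use
(2).
\end{proof}

\subsection{The central charge}
\begin{lemma}\label{real}
Let $\rho$ be an irreducible representation of a completely rational net.
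Suppose that an antiunitary involution $\Theta$ of $\H_\rho$ satisfies
$\Theta\rho_{I_+}(x)\Theta=\rho_{-I_+}(JxJ)$ for $x\in\M$. Then $\rho$ is
self-conjugate with Frobenius--Schur indicator $1$.
\end{lemma}
\begin{proof}
Localize $\rho$ in $I_0$, so that $\Theta\rho(x)\Theta=JxJ$. The unitary
$W=\Theta J$ satisfies $WxW^*=\rho(x)$ for $x\in\M$, and $JW^*J=W$. Put
$V=V_\rho$ and $R=WV$. By (\ref{V}), $Rx=\rho^2(x)R$ and
$RJxJ=\Theta\rho(x)JV=JxJR$. So $R$ is an isometry in $\M$ and belongs to
$\Hom(1,\rho^2)$. Let $a$ be the scalar $R^*\rho(R)=R^*WRW^*=V^*RW^*$. Then
$R^*V=\bar aW^*$, and hence
\[
R^*JR^*J\,V=R^*J(R^*V)J=aR^*W=aV^* .
\]
The left side preserves $\P$. Applying it to $V\Omega\in\P$ gives
$a\Omega\in\P$, so $a\geq0$.
\end{proof}

\begin{theorem}\label{central}
For every completely rational conformal net, $c\equiv c_0\bmod 8$. In
particular $c\in8\Z$ if $\mu_\A=1$.
\end{theorem}
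\begin{proof}
Take $n=2$ and $G=\{1,g\}$. The soliton $\pi=\pi_{g,1}$ acts on $\H$. By
\S\ref{cone} we have
\begin{equation}\label{reflect}
J\Phi_{r,I}(x)J=\Phi_{r,-I}(JxJ).
\end{equation}
Since $g=g^{-1}$, this and (\ref{soliton}) give
$J\pi_I(x)J=\pi_{-I}(J_\D xJ_\D)$, where $J_\D=J\otimes J$. Also $J$ commutes
with $u_g=e^{i\pi L_0}$. So Lemma \ref{real} applies to the representation
$\rho=(g,1,1)$ of $\B$, and its indicator is $1$.

We compute the indicator again by Lemma \ref{known}(2). Put $\mu=\mu_\A$, so
$\mu_\B=4\mu^2$. By Lemma \ref{current}(3), exactly one of $i,j$ is twisted in
each non-zero term, and exchanging them conjugates the term. The twisted
sectors $i=(g,\l,\pm)$ have $d_i=d_\l\mu^{1/2}$
\cite[Th.~4.5 and Prop.~7.4]{KLX}, and $\omega_i^2=\omega_\l\e(c/8)$ by Lemma
\ref{L0}. For sectors $a\neq b$ of $\A$, $\res(a\otimes b)=\res(b\otimes a)$ is
irreducible of dimension $2d_ad_b$, while $\res(a\otimes a)$ has two summands
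of dimension $d_a^2$. Thus
\[
\sum_{j\ {\rm untwisted}}d_j\omega_j^{-2}\,j
=\sum_{a,b}d_ad_b(\omega_a\omega_b)^{-2}\,\res(a\otimes b).
\]
By \cite[Lemma 9.5(1),(2)]{KLX} and Frobenius reciprocity, $\rho$ occurs in
$i\cdot\res(a\otimes b)$ with multiplicity $N_{ab}^{\bar\l}$. Since
$\sum_\l N_{ab}^{\bar\l}d_\l\omega_\l=\omega_a\omega_b\overline{Y_{ab}}$, we
get from (\ref{gauss})
\[
1={\rm Re}\Big(\frac{\e(c/8)}{\mu^{3/2}}
\sum_{a,b}\frac{d_ad_b}{\omega_a\omega_b}\overline{Y_{ab}}\Big)
={\rm Re}\,\frac{\e(c/8)\,p_-}{\mu^{1/2}}
={\rm Re}\ \e\Big(\frac{c-c_0}8\Big). \qedhere
\]
\end{proof}
So $SL(2,\Z)$ acts on $R(\A)$ for every completely rational net.

\subsection{One cycle case}
\begin{proposition}\label{tau}
Let $G$ be generated by an $n$-cycle $k$. Put $\sigma_\l=(1,\l,1)$ and
$f_\nu=(k,\nu,1)$. Then $S_{\sigma_\l f_\nu}/S_{1f_\nu}=S_{\l\nu}/S_{1\nu}$.
\end{proposition}
\begin{proof}
By \cite[Lemma 9.3(3)]{KLX} there is a sector $\tau$ of dimension one such that
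the left side equals $S_{\l,\tau\nu}/S_{1,\tau\nu}$ for all $\l,\nu$. It is
enough to show that $S_{\sigma_\l f_1}\geq0$ for all $\l$. For then the column
$\tau$ of $S$ is not orthogonal to the column $1$, and so $\tau=1$.

Localize $\l$ in $I_0$. The restrictions of the endomorphisms $\l^{\otimes n}$
and $\bar\l^{\otimes n}$ to $\B$ represent $\sigma_\l$ and $\sigma_{\bar\l}$,
and $v=V_\l^{\otimes n}$ is an isometry in
$\Hom(1,\sigma_\l\sigma_{\bar\l})$. The soliton $\pi=\pi_{k,1}$ acts on $\H$,
and $\Omega$ lies in its summand $f_1$. By Lemma \ref{loop}(1) for the net
$\B$, we have to show that
\begin{equation}\label{rp}
(\pi_{I_1}(v)\Omega,\pi_{I_2}(v)\Omega)\geq0 .
\end{equation}
Put $X_m=\Phi_{n,I_1+\pi m}(V_\l)$ for $m\in\Z/2n$. Then $\pi_{I_1}(v)$ is the
product of the commuting operators $X_m$ with $m$ even, and $\pi_{I_2}(v)$ is
the product of those with $m$ odd. By (\ref{V}) and (\ref{reflect}),
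$X_{-m}=JX_mJ$. If $0<m<n$, then $(I_1+\pi m)/n\subset I_+$, so $X_m\in\M$ and
$X_mX_{-m}$ preserves $\P$. If $m=0$ or $m=n$, then $X_m=U(f)V_\l U(f)^*$ with
$f$ commuting with the reflection, so $X_m$ preserves $\P$ by (\ref{odd}) and
(\ref{V}). Hence both vectors in (\ref{rp}) belong to $\P$.
\end{proof}

\section{The $S$ matrix and the fusion rules}
\subsection{Commuting pairs}
If $\xi$ is a finite sum of irreducible representations of $\B$ and $w$
commutes with $\xi$, put
\[
[\xi,w]=\sum_\rho\Tr\big(w|_{\Hom(\rho,\xi)}\big)\,\rho\in R(\B).
\]
This is compatible with tensor products and with restriction to subnets of
finite index. By Th.~\ref{allreps},
\begin{equation}\label{fourier}
[\pi_{g,\psi},u_h]=\sum_\sigma\sigma(h)\,(g,\psi,\sigma),\qquad h\in G_{g,\psi}.
\end{equation}
The group $SL(2,\Z)$ acts on commuting pairs $x=(g,h)$ in $G$ by
$x\mat abcd=(g^ah^c,g^bh^d)$. Thus $xT=(g,gh)$ and $xS=(h,g^{-1})$. For an
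orbit $O$ of $\langle g,h\rangle$ on the $n$ letters let
\[
\Gamma_O(x)=\{(a,b)\in\Z^2: h^a=g^b\text{ on }O\}.
\]
Then $\Gamma_O(x\gamma)=\Gamma_O(x)\gamma$. A {\it frame} of $x$ is a family $M$
of matrices $M_O=\mat{s_O}{t_O}0{r_O}$, with $r_O,s_O>0$, whose rows are bases
of the lattices $\Gamma_O(x)$. So $O$ consists of $s_O$ cycles of $g$ of length
$r_O$, and $h^{s_O}=g^{t_O}$ on $O$. A frame is unique up to replacing $M_O$ by
$T^mM_O$.
\begin{definition}
The linear map $z_{x,M}:\bigotimes_OR(\A)\to R(\B)$ is given by
\[
z_{x,M}\Big(\bigotimes_O\l_O\Big)=
\prod_O\e\Big(\frac{t_O}{r_O}\big(\Delta_{\l_O}-\frac c{24}\big)\Big)\
[\pi_{g,\psi},u_h],
\]
where $\psi$ gives the label $\l_O$ to all cycles of $g$ in $O$.
\end{definition}
\begin{theorem}\label{main}
Let $\A$ be completely rational, $G\subset\mathbb P_n$, $x$ a commuting pair in
$G$ and $\gamma\in SL(2,\Z)$. If $M,M'$ are frames of $x,x\gamma$, then
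$\gamma_O=M_O\gamma {M'_O}^{-1}\in SL(2,\Z)$ and
\begin{equation}\label{cov}
z_{x,M}\Big(\bigotimes_Ov_O\Big)\gamma
=z_{x\gamma,M'}\Big(\bigotimes_Ov_O\gamma_O\Big).
\end{equation}
\end{theorem}
The first assertion holds because the rows of $M_O\gamma$ and of $M'_O$ are
positively oriented bases of the same lattice. We call $(x,\gamma)$ {\it good}
for $G$ if (\ref{cov}) holds. This does not depend on the frames, since
replacing $M_O$ by $TM_O$ changes $z_{x,M}$ in the same way as replacing $v_O$
by $v_OT$.

\subsection{Proof of Th.~\ref{main}}
\begin{lemma}\label{reduce}
Let $x=(g,h)$ and $H=\langle g,h\rangle$.\par
(1) $(x,T)$ is good. If two of $(x,\gamma)$, $(x\gamma,\gamma')$,
$(x,\gamma\gamma')$ are good, so is the third.\par
(2) If $((g,h),S)$ is good, so is $((h,g),S)$.\par
(3) If $G=H$, then $S$ maps the range of $z_{x,M}$ into that of
$z_{xS,M'}$.\par
(4) If $(x,S)$ is good for $H$, it is good for every $G\supset H$. If it is
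good for some $G\supset H$ with the same orbits as $H$, it is good for $H$.
\end{lemma}
\begin{proof}
Ad (1): We have $[\xi,w]T=[\xi,\e(L_0-nc/24)w]$. So Lemma \ref{L0} gives
$z_{x,M}(v)T=z_{xT,MT}(v)$. The second statement is immediate from
(\ref{cov}).\par
Ad (2): Put $\gamma^\flat=F\gamma F$ with $F={\rm Diag}(1,-1)$. Then
$\overline{\varrho(\gamma)}=\varrho(\gamma^\flat)$, as one checks on $S$ and
$T$. Conjugating coefficients in the basis of sectors gives
$\overline{z_{(g,h),M}(v)}=z_{(g,h^{-1}),M^\flat}(\bar v)$. So the complex
conjugate of (\ref{cov}) says that $((g,h^{-1}),S^{-1})$ is good. Since
$(h,g)S=(g,h^{-1})$, the claim follows from (1).\par
Ad (3): Let $w=z_{x,M}(v)$ and $\chi\in\hat H$. By (\ref{fourier}) and Lemma
\ref{current}(1), $\chi\cdot w=\overline{\chi(h)}w$. By Lemma \ref{current}(2),
$wS$ involves only sectors $(h,\psi,\sigma)$. By the same lemma and the
symmetry of $S$, the coefficient of $(h,\psi,\chi\sigma)$ in $wS$ is
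$\overline{\chi(g)}$ times that of $(h,\psi,\sigma)$. If $g\notin H_{h,\psi}$,
we choose $\chi$ trivial on $H_{h,\psi}$ with $\chi(g)\neq1$, and see that
these coefficients vanish. Otherwise they are proportional to
$\sigma(g^{-1})$. Now use (\ref{fourier}).\par
Ad (4): Restriction from $\D^H$ to $\D^G$ takes the maps $z$ of $H$ to those of
$G$, and it commutes with $S$ by Lemma \ref{known}(1). This proves the first
claim. If $G$ has the same orbits as $H$, different labelings of the orbits are
not conjugate under $G$. Then the map $z_{xS,M'}$ of $G$ is injective by
(\ref{fourier}), and the second claim follows from (3).
\end{proof}

For an $n$-cycle $k$ we use the diagonal frames of $(1,k)$ and $(k,1)$, and
drop them from the notation. If $G=\langle k\rangle$, then
\begin{equation}\label{zk}
z_{(1,k)}(\l)=\sum_{\chi\in\hat G}\chi(k)\,(1,\l,\chi),\qquad
z_{(k,1)}(\l)=\sum_{\chi\in\hat G}(k,\l,\chi).
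\end{equation}
\begin{lemma}\label{base}
$((1,k),S)$ is good, that is, $z_{(1,k)}(v)S=z_{(k,1)}(vS)$.
\end{lemma}
\begin{proof}
We may take $G=\langle k\rangle$. By Lemma \ref{reduce}(3) there is a matrix
$\Sigma$ with $z_{(1,k)}(v)S=z_{(k,1)}(v\Sigma)$. Both maps in (\ref{zk}) are
$\sqrt n$ times an isometry, so $\Sigma$ is unitary. Comparing the coefficients
of $f_\nu$, we get from Lemma \ref{current}(2) and Prop.~\ref{tau}
\[
\Sigma_{\l\nu}=nS_{\sigma_\l f_\nu}=\frac{nS_{1f_\nu}}{S_{1\nu}}\,S_{\l\nu}.
\]
So each column of $\Sigma$ is a positive multiple of the same column of $S$.
Both are unit vectors, and hence $\Sigma=S$.
\end{proof}

By Lemma \ref{reduce}(1) it remains to show that $(x,S)$ is good for every
$x=(g,h)$. By Lemma \ref{reduce}(4) we may use any group containing
$H=\langle g,h\rangle$ with the same orbits. We argue by induction on $n$, the
case $n=1$ being trivial.

\medskip\noindent{\it Case 1: $H$ is not transitive.}
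Take $G=\prod_OH_O$, where $H_O$ is the group induced by $H$ on $O$. The net
$\D^G$, its $S$ matrix and the maps $z$ are then tensor products over the
orbits, and the induction hypothesis applies to each factor.

\medskip\noindent{\it Case 2: $H$ is transitive, and $g$ or $h$ is not an
$n$-cycle.}
By Lemma \ref{reduce}(2) we may assume that $x$ has a frame $M=\mat st0r$ with
$s>1$. Fix a letter, and denote its image under $g^ih^m$ by $(i,m)$, where
$i\in\Z/r$ and $0\leq m<s$. Then
\[
g(i,m)=(i+1,m),\quad h(i,m)=(i,m+1)\ \ (m<s-1),\quad h(i,s-1)=(i+t,0).
\]
Let $k$ be the $r$-cycle $i\mapsto i+1$, let $p$ be the $s$-cycle
$m\mapsto m+1$, and put $\C=(\A^{\otimes r})^{\langle k\rangle}$. The wreath
product $G=\langle k\rangle^s\rtimes\langle p\rangle$ contains $H$, and
$\B=\D^G=(\C^{\otimes s})^{\langle p\rangle}$. Let
$Z_1,Z_2:R(\C)\to R(\B)$ be the maps $z_{(1,p)},z_{(p,1)}$ of the completely
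rational net $\C$. By Lemma \ref{base},
\begin{equation}\label{ZZ}
Z_1(v)S=Z_2(vS).
\end{equation}
For $[\xi,w]\in R(\C)$ we have
\begin{equation}\label{Zxi}
Z_1[\xi,w]=[\xi^{\otimes s},u_p(1\otimes\dots\otimes1\otimes w)],\qquad
Z_2[\xi,w]=[\pi_{p,\xi},w],
\end{equation}
where $u_p$ is the cyclic shift. The second formula holds because
$\xi\mapsto\pi_{p,\xi}$ preserves intertwiners. For the first, write
$\xi=\bigoplus_\alpha\alpha\otimes1_{E_\alpha}$ and
$w=\bigoplus_\alpha1\otimes w_\alpha$. Only the summands
$\alpha^{\otimes s}\otimes 1_{E_\alpha^{\otimes s}}$ are preserved by the shift
and contribute to the trace. On $E_\alpha^{\otimes s}$ the shift composed with
$1\otimes\dots\otimes1\otimes w_\alpha$ has trace $\Tr\, w_\alpha$, as
required.

Consider the pair $y=(k,k^t)$ on $r<n$ letters. It has the frame
$M_1=\mat1t0r$, and $M=M_1{\rm Diag}(s,1)$. If $M_1'$ is a frame of
$yS=(k^t,k^{-1})$, then $M'=M_1'{\rm Diag}(1,s)$ is a frame of $xS$, and
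\begin{equation}\label{same}
MS{M'}^{-1}=M_1S{M_1'}^{-1}.
\end{equation}
We claim that
\begin{equation}\label{iterate}
Z_1z_{y,M_1}=z_{x,M},\qquad Z_2z_{yS,M_1'}=z_{xS,M'} .
\end{equation}
The scalar factors agree, because the ratios $t_O/r_O$ do. For
$\xi=\pi_{k,\l}$ and $w=u_{k^t}$, the definitions give
$\xi^{\otimes s}=\pi_{g,\l}$ and $u_p(1\otimes\dots\otimes1\otimes w)=u_h$.
With (\ref{Zxi}) this proves the first equation. For the second, the cycles of
$k^t$, of length $r'$ and with letters $i_\kappa$, correspond to the cycles of
$h$, of length $r's$ and with letters $(i_\kappa,0)$. We have
\[
(i_\kappa+at,m)=h^{as+m}(i_\kappa,0),\qquad
\frac1{r'}\Big(\frac{\theta+2\pi m}s+2\pi a\Big)=\frac{\theta+2\pi(as+m)}{r's}.
\]
By (\ref{soliton}) this shows that $\pi_{p,\xi}=\pi_{h,\l}$ on $\B$ for
$\xi=\pi_{k^t,\l}$. Taking $m=0$, it also shows that $u_{k^{-1}}$ and
$u_{g^{-1}}$ perform the same rotations and the same permutation of the
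factors. This proves (\ref{iterate}). Since $(y,S)$ is good by induction,
(\ref{ZZ}), (\ref{same}) and (\ref{iterate}) show that $(x,S)$ is good.

\medskip\noindent{\it Case 3: $g$ and $h$ are $n$-cycles.}
Then $h=g^b$ with $b$ prime to $n$. Take $G=\langle g\rangle$. Let $N$ be a
common multiple of $n$ and of the orders of the $T$ matrices of $\A$ and $\B$.
Change $b$ modulo $n$ so that it is prime to $N$, and choose $a$ with
$ab\equiv1\bmod nN$. Put
\[
\gamma=T^aST^bST^a=\begin{pmatrix}ab-1&a(ab-2)\\ b&ab-1\end{pmatrix}.
\]
Lemma \ref{base} gives $z_{(1,h)}(\l)S=z_{(h,1)}(\l S)$. Apply the automorphism
$\e(1/N)\mapsto\e(a/N)$ to the coefficients of this equation. It takes
$\chi(h)$ to $\chi(g)$, so by (\ref{zk}) and Lemma \ref{known}(3) we get
\[
z_{(1,g)}(\l)\gamma=z_{(h,1)}(\l\gamma).
\]
Now $(1,g)\gamma=(h,1)$, and
\[
\gamma_O=\begin{pmatrix}n&0\\0&1\end{pmatrix}\gamma
\begin{pmatrix}1&0\\0&n\end{pmatrix}^{-1}
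=\begin{pmatrix}n(ab-1)&a(ab-2)\\ b&(ab-1)/n\end{pmatrix}\equiv\gamma\bmod N .
\]
Thus $\l\gamma_O=\l\gamma$, and $((1,g),\gamma)$ is good. It is the composite
of the steps
\[
(1,g)\xrightarrow{T^a}(1,g)\xrightarrow{S}(g,1)\xrightarrow{T^b}(g,h)
\xrightarrow{S}(h,g^{-1})\xrightarrow{T^a}(h,1).
\]
All steps but the fourth are already known to be good. By Lemma
\ref{reduce}(1) the fourth is good as well. This completes the proof of
Th.~\ref{main}.\qed

\subsection{Fusion rules}
For a commuting pair $x$ with frame $M$, and a frame $M'$ of $xS$, define
\[
P_O(x)=T^{-t_O/r_O}\,\varrho\big(M_OS{M_O'}^{-1}\big)\,T^{t'_O/r'_O},
\]
where all matrices are those of $\A$. This does not depend on the frames. For
$n=2$ and $x=(g,g)$ with $g\neq1$, the choice $t=-1$, $t'=1$ gives the matrix
$P=T^{1/2}ST^2ST^{1/2}$ of \cite{BHS,KLX}.
\begin{theorem}\label{fusion}
Let $\A$ be completely rational and let $G\subset\mathbb P_n$ be any subgroup.
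The $S$ matrix of $(\A^{\otimes n})^G$ is
\begin{multline*}
S_{(g,\psi,\sigma),(g',\psi',\sigma')}=\frac1{|G_{g,\psi}||G_{g',\psi'}|}
\sum_k\overline{\sigma(kg'k^{-1})}\ \overline{\sigma'(k^{-1}gk)}\\
\times\prod_OP_O(g,kg'k^{-1})_{\psi(O),(k\psi')(O)} .
\end{multline*}
The sum is over the $k\in G$ with $kg'k^{-1}\in G_{g,\psi}$ and
$k^{-1}gk\in G_{g',\psi'}$, and the product is over the orbits of
$\langle g,kg'k^{-1}\rangle$. With this matrix the fusion rules are
\[
N_{\rho_1\rho_2}^{\rho_3}=\sum_\rho
\frac{S_{\rho_1\rho}S_{\rho_2\rho}\overline{S_{\rho_3\rho}}}{S_{1\rho}},
\]
where $\rho$ runs over the $G$-orbits of triples. In particular all these
expressions in the chiral data of $\A$ are non-negative integers.
\end{theorem}
\begin{proof}
By (\ref{fourier}),
$(g,\psi,\sigma)=|G_{g,\psi}|^{-1}\sum_{h\in G_{g,\psi}}
\overline{\sigma(h)}[\pi_{g,\psi},u_h]$. By Th.~\ref{main},
\[
[\pi_{g,\psi},u_h]S=\sum_\phi\prod_OP_O(g,h)_{\psi(O),\phi(O)}\
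[\pi_{h,\phi},u_{g^{-1}}],
\]
where $\phi$ runs over the labelings of the orbits of $\langle g,h\rangle$. The
sector $(g',\psi',\sigma')$ occurs in $[\pi_{h,\phi},u_{g^{-1}}]$ only if
$(h,\phi)=(kg'k^{-1},k\psi')$ for some $k$. There are then $|G_{g',\psi'}|$
such $k$, and the coefficient is $\overline{\sigma'(k^{-1}gk)}$. This gives the
$S$ matrix, and the Verlinde formula gives the rest.
\end{proof}

\section{Modularity of the characters}
\subsection{Convergence and positivity}
Part (1) below is due to \cite{HT} for the vacuum sector. Like \cite{HT} we
start from the split property and average over rotations; analyticity in the
rotation parameter is also the main tool of \cite{MTW}. The weight in our
average is the one of Carleman's formula.
\begin{proposition}\label{positive}
Let $\A$ be completely rational and $\beta>0$. Then:\par
(1) $\Tr_{\H_\l}e^{-\beta L_0}<\infty$ for every irreducible $\l$;\par
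(2) $\sum_\l S_{\rho\l}\Tr_{\H_\l}e^{-\beta L_0}\geq0$ for every irreducible
$\rho$.
\end{proposition}
We use the notation of \S\ref{cone}. Let $\hat\omega=(\omega\otimes\omega)E$,
where $\omega\otimes\omega$ is the product state on
$\N\simeq\A(I_0)\otimes\A(-I_0)$. Let $\hat\Omega$ and $\hat\Delta$ be the GNS
vector and the modular operator of $(\hat\N,\hat\omega)$. By (\ref{LR}) the GNS
space is the orthogonal sum of the closures $\K_\l$ of $V_\l^*\N\hat\Omega$. We
call $\eta$ a {\it density} of a functional $\varphi$ on $\hat\N$ if
$\varphi(a)=(\hat\Delta^{1/4}a\hat\Omega,\eta)$ for all $a\in\hat\N$.
\begin{lemma}\label{density}
The spaces $\K_\l$ reduce $\hat\Delta$. The vacuum state of $\hat\N$ has a
density $\eta=\bigoplus\eta_\l$ if and only if
$\Tr_{\H_\l}e^{-4\ell L_0}<\infty$ for all $\l$, and then
$\|\eta_\l\|^2=d_\l\Tr_{\H_\l}e^{-4\ell L_0}$.
\end{lemma}
\begin{proof}
By (\ref{LR}), the map
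\[
d_\l V_\l^*xJyJ\hat\Omega\mapsto x\Omega\otimes\overline{y\Omega},
\qquad x,y\in\A(I_0),
\]
identifies $\K_\l$ with $\H\otimes\overline\H$. Also by (\ref{LR}), the spaces
$V_\l^*\N\hat\Omega$ are orthogonal for the form
$\|\hat\Delta^{1/2}a\hat\Omega\|^2=\hat\omega(aa^*)$, so the $\K_\l$ reduce
$\hat\Delta$. The map $b\mapsto E(V_\l^*bV_\l)$ is a normal left inverse of the
irreducible endomorphism $\l\bar\l$ of $\N$. By uniqueness it is
$\Psi_\l\otimes\Psi_{\bar\l}$. Hence for $a=d_\l V_\l^*b$, $b\in\N$, we have
$\hat\omega(aa^*)=d_\l^2(\omega\Psi_\l\otimes\omega\Psi_{\bar\l})(bb^*)$. This
means that $\hat\Delta=D_{I_0}\otimes\overline{D_{I_0}}$ on $\K_\l$.

The vector $V_\l\Omega\in\P$ represents $\omega\Psi_\l$ on $\M$, so
$Jy^*V_\l\Omega=d_\l^{-1/2}D_{I_+}^{1/2}y\Omega$. With
$A_\l=W_\l^*e^{-2\ell L_0}W_\l$, (\ref{BDL}) gives
\begin{align*}
\omega(d_\l V_\l^*xJyJ)&=d_\l(x\Omega,Jy^*V_\l\Omega)
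=d_\l^{1/2}(D_{I_+}^{1/4}x\Omega,D_{I_+}^{1/4}y\Omega)\\
&=d_\l^{1/2}(A_\l D_{I_0}^{1/4}x\Omega,D_{I_0}^{1/4}y\Omega).
\end{align*}
So on a dense subspace of $\K_\l$ the functional
$\hat\Delta^{1/4}a\hat\Omega\mapsto\omega(a)$ is
$\xi\otimes\bar\zeta\mapsto d_\l^{1/2}(A_\l\xi,\zeta)$. It is bounded exactly
when $A_\l$ is Hilbert--Schmidt, and its squared norm is then
$d_\l\Tr\,A_\l^2$. The elements $xJyJ$ span a weakly dense $*$-subalgebra of
$\N$, so the lemma follows by normality.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{positive}]
Ad (1): Take $\delta=\pi/3$ and $K=(\pi/24,23\pi/24)$. By the split property
some unit vector $\xi\in\H$ induces $\omega\otimes\omega$ on
$\A(K)\vee\A(K+\pi)$. Since $\Omega$ is cyclic for the commutant, we can apply
a unitary of the commutant to arrange $(\xi,\Omega)\neq0$. Let $X$ be the set
of $\theta\in S^1$ such that the arc $I_0$ lies in $K+\theta$ or in
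$K+\theta+\pi$. Its normalized measure is $7/12$. For $\theta\in X$ the vector
$\xi_\theta=e^{i\theta L_0}\xi$ induces $\omega\otimes\omega$ on $\N$, because
$-I_0=I_0+\pi$ in $S^1$. The Pimsner--Popa inequality $a^*a\leq\mu_\A E(a^*a)$
gives
\[
\|a\xi_\theta\|\leq\mu_\A^{1/2}\|a\hat\Omega\|,\qquad a\in\hat\N,\ \theta\in X.
\]
Let $F$ be holomorphic in the unit disc, with $F(0)=0$, and with real part the
Poisson integral of the function equal to $5/12$ on $X$ and to $-7/12$
elsewhere. For $k=0,1,\dots$ the function $e^{kF}$ is bounded and holomorphic.
Since $L_0\geq0$ has kernel $\mathbb C\Omega$,
\[
\int_{S^1}e^{kF(e^{i\theta})}\xi_\theta\,\frac{d\theta}{2\pi}=(\xi,\Omega)\Omega .
\]
The integral over the complement of $X$ has norm at most $e^{-7k/12}$. Taking
successive differences of the integrals over $X$ we obtain
$\Omega=\sum_{k\geq0}\zeta_k$ with
\[
\|\zeta_k\|\leq Ce^{-7k/12},\qquad
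\|a\zeta_k\|\leq Ce^{5k/12}\|a\hat\Omega\|\quad(a\in\hat\N).
\]
Hence $|(a\zeta_k,\zeta_l)|$ is at most $C^2e^{(5k-7l)/12}\|a\hat\Omega\|$, and
also at most $C^2e^{(5l-7k)/12}\|a^*\hat\Omega\|$. The first bound gives
$(a\zeta_k,\zeta_l)=(a\hat\Omega,\eta_{kl})$ with
$\|\eta_{kl}\|\leq C^2e^{(5k-7l)/12}$. As
$\|a^*\hat\Omega\|=\|\hat\Delta^{1/2}a\hat\Omega\|$, the second gives
$\|\hat\Delta^{-1/2}\eta_{kl}\|\leq C^2e^{(5l-7k)/12}$. By the Schwarz
inequality $\|\hat\Delta^{-1/4}\eta_{kl}\|\leq C^2e^{-(k+l)/12}$. So
$\sum_{k,l}\hat\Delta^{-1/4}\eta_{kl}$ converges and is a density of $\omega$.

By Lemma \ref{density}, (1) holds for $\beta_0=4\ell(\pi/3)$, a number which
does not depend on the net. Apply this to the cyclic orbifold of
$\A^{\otimes n}$ and to the $n$ summands of $\pi_{g,\l}$, with $g$ an
$n$-cycle. By Lemma \ref{L0} we get $\Tr_{\H_\l}e^{-\beta_0L_0/n}<\infty$ for
every $n$.\par
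Ad (2): Choose $\delta$ with $4\ell=\beta$. By (1), $\omega$ has a density
$\eta$. Localize $\rho$ in $(-\delta,\delta)$. It acts trivially on $\N$, so by
Lemma \ref{loop}(2) the state $\omega\Psi_\rho$ of $\hat\N$ is
$\overline{y(\l,\rho)}\,\omega$ on $V_\l^*\N$. Thus it has the density
$\eta^\rho=\bigoplus_\l y(\l,\rho)\eta_\l$. The natural cone of
$(\hat\N,\hat\Omega)$ is self-dual and is the closure of
$\hat\Delta^{1/4}\hat\N_+\hat\Omega$, so it contains the density of every state
which has one. Therefore
\[
0\leq(\eta^\rho,\eta)=\sum_\l y(\l,\rho)\,d_\l\Tr_{\H_\l}e^{-\beta L_0}
=\frac{\mu_\A^{1/2}}{d_\rho}\sum_\l S_{\rho\l}\Tr_{\H_\l}e^{-\beta L_0}.
\qedhere
\]
\end{proof}

\subsection{Expansions at the cusps}
By Prop.~\ref{positive}(1) the characters
$\ch_\l(\tau)=\Tr_{\H_\l}\e(\tau(L_0-c/24))$ are holomorphic in the upper half
plane. Extend them linearly to $\ch_v$, $v\in R(\A)$. We have
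$\ch_v(\tau+1)=\ch_{vT}(\tau)$. Also $\ch_{vS^2}=\ch_v$, since conjugate
sectors have antiunitarily equivalent Hamiltonians. So for
$a\in\Q\cup\{\infty\}$ the function
\[
X_v(a,\tau)=\ch_{v\gamma^{-1}}(\gamma\tau),\qquad
\gamma\in SL(2,\Z),\ \gamma a=\infty,
\]
does not depend on the choice of $\gamma$. By definition
\begin{equation}\label{Xcov}
X_v(\gamma a,\gamma\tau)=X_{v\gamma}(a,\tau)\quad(\gamma\in SL(2,\Z)),
\qquad X_v(\infty,\tau)=\ch_v(\tau).
\end{equation}
We want to show that $X_v(a,\tau)$ does not depend on $a$. Let ${\cal W}$ be
the space of functions $\sum_ib_i\chi_i$ on $\Q$, where $\sum|b_i|<\infty$ and
the $\chi_i$ are unitary characters of the discrete group $(\Q,+)$.

We use the theorem of Edrei and Thoma \cite{Th,BO}: if a homomorphism from the
ring of symmetric functions to $\mathbb C$ is non-negative on all Schur
functions, there are summable families of positive numbers $\alpha_i,\beta_i$
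such that the power sum $p_s$ is mapped to
$\sum_i\alpha_i^s-\sum_i(-\beta_i)^s$ for all $s\geq2$.
\begin{lemma}\label{ap}
For all $v$ and $\tau$, the function $a\mapsto X_v(a,\tau)$ on $\Q$ belongs to
${\cal W}$.
\end{lemma}
\begin{proof}
Consider first any permutation orbifold $\B$, and let
$w=z_{x,M}(\bigotimes v_O)$. On the factors belonging to an orbit $O$, the
operator $u_h$ is a cyclic shift of $s_O$ factors composed with rotations of
total angle $2\pi t_O/r_O$. So Lemma \ref{L0} gives
$\ch^\B_w(\tau)=\prod_O\ch_{v_O}(M_O\tau)$. Apply this to $wS^{-1}$, using
Th.~\ref{main} and a frame $M'$ of $xS^{-1}$. The matrix $M'_OSM_O^{-1}$ takes
$t_O/r_O$ to $\infty$, so we get
\begin{equation}\label{XB}
X^\B_w(0,\tau)=\ch^\B_{wS^{-1}}(S\tau)=\prod_OX_{v_O}(t_O/r_O,M_O\tau).
\end{equation}
On the other hand, Prop.~\ref{positive}(2) for $\B$ says that
$X^\B_\rho(0,iy)\geq0$ for every sector $\rho$ and every $y>0$.

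Fix a sector $\l$ of $\A$ and put
\[
F(a,y)=\e\big(-a(\Delta_\l-\tfrac c{24})\big)X_\l(a,a+iy),\qquad
a\in\Q,\ {\rm Re}\,y>0 .
\]
By (\ref{Xcov}) this has period $1$ in $a$. Take
$G=(\Z/r)^m\rtimes\mathbb P_m\subset\mathbb P_{rm}$, and let $g$ be the central
element $(1,\dots,1)\in(\Z/r)^m$. Then $G_{g,\l}=G$. For
$h=(t_1,\dots,t_m;p)$ the orbits $O$ of $\langle g,h\rangle$ correspond to the
cycles of $p$. Here $r_O=r$, $s_O$ is the length of the cycle, and $t_O$ is the
sum of the $t_i$ along it. For $y>0$, (\ref{fourier}) and (\ref{XB}) give
\[
\prod_OF(t_O/r,s_Oy)=\sum_{\sigma\in\hat G}\sigma(h)X^\B_{(g,\l,\sigma)}(0,iry).
\]
So the left side has a non-negative inner product with every character of $G$.
Take the character $h\mapsto\chi(t_1+\dots+t_m)\nu(p)$, where $\chi$ and $\nu$
are irreducible characters of $\Z/r$ and $\mathbb P_m$. We obtain
\[
\frac1{m!}\sum_{p\in\mathbb P_m}\nu(p)\prod_OF_\chi(s_Oy)\geq0,\qquad
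F_\chi(y):=\frac1r\sum_{t\in\Z/r}\overline{\chi(t)}F(t/r,y).
\]
By the formula of Frobenius, the left side is the value of the Schur function
of $\nu$ under $p_s\mapsto F_\chi(sy)$. Since $m$ and $\nu$ are arbitrary, the
theorem of Edrei and Thoma gives, for each $y>0$, a signed measure
$n_y=\sum\delta_{\alpha_i}-\sum\delta_{-\beta_i}$ on $\R\setminus\{0\}$ with
\begin{equation}\label{moments}
F_\chi(sy)=\int u^s\,dn_y(u),\qquad s\geq2 .
\end{equation}
These moments determine $n_y$, because $u^2dn_y$ is a finite measure with
bounded support. For $k\geq2$ and all $s\geq1$ we have
$F_\chi(sy)=\int u^{ks}dn_{y/k}$. So $n_y$ is the image of $n_{y/k}$ under
$u\mapsto u^k$. The case $k=2$ shows that there are no $\beta_i$, for any $y$,
and that (\ref{moments}) holds for $s=1$ as well. It follows that
$F_\chi(y)=\int u^ydn_1(u)$ for all rational $y>0$. Both sides are then
holomorphic for ${\rm Re}\,y>0$, so they agree there.

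Summing over $\chi$ we find an absolutely convergent expansion
$F(a,y)=\sum_\alpha c_\alpha(a)\alpha^y$ over distinct numbers $\alpha>0$,
whose coefficients are determined by $F(a,\cdot)$. For every $r$, the
restriction of $c_\alpha$ to $\frac1r\Z/\Z$ is a sum of $c_\alpha(0)<\infty$
characters. Since the dual of $\Q/\Z$ is compact, $c_\alpha$ is itself a sum of
$c_\alpha(0)$ characters of $\Q/\Z$. Put $y=-i(\tau-a)$. Then
\[
X_\l(a,\tau)=\sum_\alpha\alpha^{-i\tau}\cdot
\e\big(a(\Delta_\l-\tfrac c{24})\big)\,\alpha^{ia}\,c_\alpha(a).
\]
This belongs to ${\cal W}$, because
$\sum_\alpha c_\alpha(0)|\alpha^{-i\tau}|=F(0,{\rm Im}\,\tau)<\infty$.
\end{proof}

The next lemma rests on the vanishing of Kloosterman averages over $\Q$.
Results of this kind for countable fields are due to Bj\"orklund and Fish; we
prove what we need.
\begin{lemma}\label{kloos}
If $f,f'\in{\cal W}$ and $f(a)=f'(1/a)$ for all $a\neq0$, then $f$ is constant.
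\end{lemma}
\begin{proof}
The affine group of $\Q$ is solvable, so there is a mean $\mathfrak m$ on
$\ell^\infty(\Q)$ invariant under translations and dilations. Points have mass
zero, and distinct characters are orthonormal for $\mathfrak m$. Let
$\chi,\chi'$ be characters with $\chi\neq1$, and put
$K(t)=\mathfrak m(\chi(ta)\chi'(1/a))$, the mean being taken in $a$. The
characters $\chi(t\,\cdot)$, $t\in\Q$, are distinct, so
$\sum_t|K(t)|^2\leq1$ by Bessel's inequality. Put
$e_k(a)=\chi(2^ka)\chi'(2^{-k}/a)$. By dilation invariance
$\mathfrak m(e_k)=K(1)$, and
\[
\mathfrak m(e_k\bar e_l)=K(2-2^{k-l}-2^{l-k}),\qquad k\neq l,
\]
which tends to $0$ as $|k-l|\to\infty$. Hence
$|K(1)|^2\leq\mathfrak m\big(|\frac1N\sum_{k=1}^Ne_k|^2\big)\to0$, and
$K(1)=0$. Expanding $f'$ in characters we conclude that
$\mathfrak m(\chi f)=0$ for all $\chi\neq1$. So only the trivial character
occurs in $f$.
\end{proof}

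\begin{theorem}\label{modular}
Let $\A$ be a completely rational conformal net. Its characters converge in the
upper half plane, and
\[
\ch_\l(-1/\tau)=\sum_\nu S_{\l\nu}\,\ch_\nu(\tau),\qquad
\ch_\l(\tau+1)=T_{\l\l}\,\ch_\l(\tau).
\]
\end{theorem}
\begin{proof}
By (\ref{Xcov}), $X_{vS}(a,\tau)=X_v(-1/a,-1/\tau)$. Lemmas \ref{ap} and
\ref{kloos} show that $X_{vS}(a,\tau)$ does not depend on $a\in\Q$. As $S$ is
invertible, the same holds for every $X_v$. Moreover
\[
X_v(\infty,S\tau)=X_{vS}(0,\tau)=X_{vS}(1,\tau)=X_v(-1,S\tau).
\]
So $X_v(a,\tau)=\ch_v(\tau)$ for all $a\in\Q\cup\{\infty\}$, and (\ref{Xcov})
becomes $\ch_v(\gamma\tau)=\ch_{v\gamma}(\tau)$.
\end{proof}

\begin{corollary}\label{KW}
For every irreducible representation $\l$ of a completely rational net, as
$\beta\to0^+$,
\[
\Tr_{\H_\l}e^{-\beta L_0}\sim\frac{d_\l}{\sqrt{\mu_\A}}\,e^{\pi^2c/6\beta},
\qquad\text{and hence}\qquad
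\frac{\Tr_{\H_\l}e^{-\beta L_0}}{\Tr_{\H}\,e^{-\beta L_0}}\to d_\l .
\]
\end{corollary}
\begin{proof}
Take $\tau=2\pi i/\beta$ in Th.~\ref{modular}. Only the vacuum sector contains
a vector of energy zero \cite{GL}, and this vector is unique up to a scalar. So
the leading term is $S_{\l1}\e(-c\tau/24)$.
\end{proof}

\begin{thebibliography}{99}
{\footnotesize
\bibitem{B3} P. Bantay, {\it The Frobenius--Schur indicator in conformal field
theory}, Phys. Lett. B {\bf 394} (1997).
\bibitem{B1} P. Bantay, {\it Characters and modular properties of permutation
orbifolds}, hep-th/9708120; {\it Permutation orbifolds}, hep-th/9910079.
\bibitem{B2} P. Bantay, {\it The kernel of the modular representation and the
Galois action in RCFT}, Commun. Math. Phys. {\bf 233} (2003).
\bibitem{BDM} K. Barron, C. Dong, G. Mason, {\it Twisted sectors for tensor
product vertex operator algebras associated to permutation groups}, Commun.
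Math. Phys. {\bf 227} (2002).
\bibitem{BCKLM} V. Benedetti, H. Casini, Y. Kawahigashi, R. Longo, J. M. Magan,
{\it Modular invariance as completeness}, Phys. Rev. D {\bf 110} (2024).
\bibitem{BJ} M. Bischoff, C. Jones, {\it Computing fusion rules for spherical
$G$-extensions of fusion categories}, Selecta Math. {\bf 28} (2022).
\bibitem{BE} J. B\"ockenhauer, D. E. Evans, {\it Modular invariants from
subfactors: type I coupling matrices and intermediate subfactors}, Commun.
Math. Phys. {\bf 213} (2000).
\bibitem{BHS} L. Borisov, M. B. Halpern, C. Schweigert, {\it Systematic
approach to cyclic orbifolds}, hep-th/9701061.
\bibitem{BO} A. Borodin, G. Olshanski, {\it Representations of the Infinite
Symmetric Group}, Cambridge University Press, 2017.
\bibitem{BDL} D. Buchholz, C. D'Antoni, R. Longo, {\it Nuclearity and thermal
states in conformal field theory}, Commun. Math. Phys. {\bf 270} (2007),
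math-ph/0603083.
\bibitem{Ca} S. Carpi, {\it On the representation theory of Virasoro nets},
Commun. Math. Phys. {\bf 244} (2004).
\bibitem{CW} S. Carpi, M. Weiner, {\it On the uniqueness of diffeomorphism
symmetry in conformal field theory}, Commun. Math. Phys. {\bf 258} (2005).
\bibitem{DFK} C. D'Antoni, K. Fredenhagen, S. K\"oster, {\it Implementation of
conformal covariance by diffeomorphism symmetry}, Lett. Math. Phys. {\bf 67}
(2004).
\bibitem{DLN} C. Dong, X. Lin, S.-H. Ng, {\it Congruence property in conformal
field theory}, Algebra Number Theory {\bf 9} (2015).
\bibitem{DRX} C. Dong, L. Ren, F. Xu, {\it $S$-matrix in orbifold theory},
arXiv:2009.02612.
\bibitem{EJP} C. Edie-Michell, C. Jones, J. Plavnik, {\it Fusion rules for
$\Z/2\Z$ permutation gauging}, arXiv:1804.01657.
\bibitem{GF} F. Gabbiani, J. Fr\"ohlich, {\it Operator algebras and conformal
field theory}, Commun. Math. Phys. {\bf 155} (1993).
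\bibitem{Gui} B. Gui, {\it Genus-zero permutation-twisted conformal blocks for
tensor product vertex operator algebras: the tensor-factorizable case},
arXiv:2111.04662.
\bibitem{GL} D. Guido, R. Longo, {\it The conformal spin and statistics
theorem}, Commun. Math. Phys. {\bf 181} (1996).
\bibitem{H} A. Henriques, {\it Loop groups and diffeomorphism groups of the
circle as colimits}, Commun. Math. Phys. {\bf 366} (2019).
\bibitem{HT} A. Henriques, J. Tener, {\it A genus zero functorial CFT
associated to the vacuum sector of a conformal net}, arXiv:2608.24437.
\bibitem{Hu} Y.-Z. Huang, {\it Rigidity and modularity of vertex tensor
categories}, Commun. Contemp. Math. {\bf 10} (2008).
\bibitem{ILP} M. Izumi, R. Longo, S. Popa, {\it A Galois correspondence for
compact groups of automorphisms of von Neumann algebras with a generalization
to Kac algebras}, J. Funct. Anal. {\bf 155} (1998).
\bibitem{KLX} V. G. Kac, R. Longo, F. Xu, {\it Solitons in affine and
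permutation orbifolds}, Commun. Math. Phys. {\bf 253} (2005), math/0312512.
\bibitem{K} Y. Kawahigashi, {\it Conformal field theory, vertex operator
algebras and operator algebras}, arXiv:1711.11349.
\bibitem{KL} Y. Kawahigashi, R. Longo, {\it Noncommutative spectral invariants
and black hole entropy}, Commun. Math. Phys. {\bf 257} (2005).
\bibitem{KLM} Y. Kawahigashi, R. Longo, M. M\"uger, {\it Multi-interval
subfactors and modularity of representations in conformal field theory},
Commun. Math. Phys. {\bf 219} (2001).
\bibitem{KO} A. Kirillov, V. Ostrik, {\it On a $q$-analogue of the McKay
correspondence and the ADE classification of $\widehat{sl}_2$ conformal field
theories}, Adv. Math. {\bf 171} (2002).
\bibitem{LiR} Z. Liu, Y. Ruan, {\it On $\Z/2\Z$ permutation gauging},
arXiv:2408.17195.
\bibitem{L} R. Longo, {\it An analogue of the Kac--Wakimoto formula and black
hole conditional entropy}, Commun. Math. Phys. {\bf 186} (1997).
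\bibitem{LX} R. Longo, F. Xu, {\it Topological sectors and a dichotomy in
conformal field theory}, Commun. Math. Phys. {\bf 251} (2004).
\bibitem{MS} A. Mar\'{\i}n-Salvador, {\it Balanced tensor categories of
representations of fixed-points conformal nets}, arXiv:2606.06402.
\bibitem{MTW} V. Morinelli, Y. Tanimoto, M. Weiner, {\it Conformal covariance
and the split property}, Commun. Math. Phys. {\bf 357} (2018).
\bibitem{Mu} M. M\"uger, {\it Conformal orbifold theories and braided crossed
$G$-categories}, Commun. Math. Phys. {\bf 260} (2005).
\bibitem{NS} S.-H. Ng, P. Schauenburg, {\it Frobenius--Schur indicators and
exponents of spherical categories}, Adv. Math. {\bf 211} (2007).
\bibitem{O} OpenAI, {\it Strongly rational unitary vertex operator algebras and
conformal nets}, preprint (2026), github.com/openai/math.
\bibitem{T} M. Takesaki, {\it Theory of Operator Algebras II}, Springer, 2003.
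\bibitem{Th} E. Thoma, {\it Die unzerlegbaren, positiv-definiten
Klassenfunktionen der abz\"ahlbar unendlichen, symmetrischen Gruppe}, Math. Z.
{\bf 85} (1964).
\bibitem{W} M. Weiner, {\it Conformal covariance and positivity of energy in
charged sectors}, Commun. Math. Phys. {\bf 265} (2006).
\bibitem{X1} F. Xu, {\it Algebraic orbifold conformal field theories}, Proc.
Natl. Acad. Sci. USA {\bf 97} (2000).
\bibitem{X2} F. Xu, {\it Some computations in the cyclic permutations of
completely rational nets}, math/0511662.
\bibitem{X3} F. Xu, {\it Mutual information and the global index for conformal
nets}, arXiv:2612.01718.
\bibitem{Z} Y. Zhu, {\it Modular invariance of characters of vertex operator
algebras}, J. Amer. Math. Soc. {\bf 9} (1996).
}
\end{thebibliography}
\end{document}
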